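\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\Abs}[1]{\left\lvert #1 \right\rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Density of quasiconformal Jacobians]
{Quasiconformal Jacobians are dense among planar strong $A_\infty$ weights}
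\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every strong $A_\infty$ weight in the plane agrees with the Jacobian of a
quasiconformal mapping up to an arbitrarily small power of the ratio of scales. Thus the
question of David and Semmes, answered in the negative by Laakso and Bishop, has an
affirmative answer once an arbitrarily small loss of exponent is allowed. We characterize the
$A_\infty$ weights that admit such an approximation by a chain inequality. It follows that
Ahlfors regular, linearly locally connected planes have quasisymmetric parametrizations with
exponents arbitrarily close to $1$. The theorem is false in $\R^3$.
\end{abstract}

\maketitle

\section{Introduction}

Given a weight $w$ on $\R^n$, $n\ge2$, write $w(E)=\int_Ew$ and
\[
\delta_w(x,y)=w(B_{xy})^{1/n},
\]
where $B_{xy}$ is the ball with diameter $[x,y]$. If $w$ is the Jacobian $J_f$ of a
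quasiconformal mapping $f\colon\R^n\to\R^n$, then $\delta_w(x,y)$ is comparable to
$\abs{f(x)-f(y)}$. A doubling weight for which $\delta_w$ is comparable to a metric is called
a \emph{strong $A_\infty$ weight}; such weights belong to the Muckenhoupt class $A_\infty$.
David and Semmes~\cite{DS90} asked which weights are comparable to quasiconformal Jacobians,
and whether all strong $A_\infty$ weights are. We show that in the plane they all are, up to an
arbitrarily small loss of exponent.

\begin{definition}\label{defcomp}
Let $\eps\ge0$. Two weights $v$ and $w$ are \emph{$\eps$-comparable} if there is a constant $C$
such that for all balls $B'\subset B$
\begin{equation}\label{comp}
\Abs{\log\frac{v(B')}{w(B')}-\log\frac{v(B)}{w(B)}}\le \eps\log\frac{\diam B}{\diam B'}+C.
\end{equation}
\end{definition}

For $\eps=0$ this is ordinary comparability, by the Lebesgue differentiation theorem. Any two
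doubling weights satisfy~\eqref{comp} with some $\eps$.

\begin{theorem}\label{main}
Let $w$ be a strong $A_\infty$ weight on $\R^2$ and let $\eps>0$. There is a quasiconformal
mapping $f\colon\R^2\to\R^2$ such that $J_f$ is $\eps$-comparable to $w$. The dilatation of $f$
and the constant in~\eqref{comp} depend only on $\eps$ and on the constants of $w$.
\end{theorem}

Neither the loss nor the restriction to the plane can be removed. The case $\eps=0$ is
Question~1 of Heinonen and Semmes~\cite{HS97}. It was disproved by Laakso~\cite{La02}, and by
Bishop~\cite{Bi07} even for $A_1$ weights; see the survey~\cite{DPT}. In $\R^3$ an example of
Semmes~\cite{Se96} rules out small positive $\eps$ as well (Remark~\ref{space}).

The earlier positive results known to us concern weights of a special form, for which they give
$\eps=0$. They cover conformal factors of surfaces with bounded integral
curvature~\cite{BL03}, exponentials of critical Sobolev functions in the plane~\cite{BHS04},
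exponentials of small logarithmic potentials~\cite{BHS08}, and the powers of Riesz potentials
that arise from monotone mappings in~\cite{KM05} and~\cite{KMW07}. Theorem~\ref{main} requires
no structure or smallness. It applies to the weights of Laakso and Bishop and to all $A_1$
weights, among them the Riesz potentials about which Kovalev, Maldonado and Wu ask
in~\cite[Section~2]{KMW07}.

Theorem~\ref{main} is a special case of the following description of the closure of the
quasiconformal Jacobians. The exact problem, with $\eps=0$, remains open.

\begin{theorem}\label{char}
For an $A_\infty$ weight $w$ on $\R^2$ the following are equivalent.
\begin{enumerate}[(i)]
\item\label{c1} For every $\eps>0$ the weight $w$ is $\eps$-comparable to the Jacobian of a
quasiconformal mapping of $\R^2$.
\item\label{c2} For every $\eps>0$ there is $C_\eps$ such that
\begin{equation}\label{chain}
\delta_w(x_0,x_m)\le C_\eps T^\eps\sum_{i=1}^m\delta_w(x_{i-1},x_i)
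\end{equation}
whenever $T\ge1$ and $\abs{x_i-x_{i-1}}\ge\abs{x_0-x_m}/T$ for $i=1,\dots,m$.
\end{enumerate}
The constants in~\eqref{c1} depend only on $\eps$, the $A_\infty$ constants of $w$, and the
constants in~\eqref{c2}.
\end{theorem}

Strong $A_\infty$ weights satisfy~\eqref{chain} with $\eps=0$.

The Jacobian problem is closely tied to the bi-Lipschitz parametrization of metric spaces.
A homeomorphism $F\colon(X,d)\to\R^2$ is \emph{$\eta$-quasisymmetric} if
\[
\frac{\abs{F(x)-F(y)}}{\abs{F(x)-F(z)}}\le\eta\left(\frac{d(x,y)}{d(x,z)}\right)
\]
for all distinct $x,y,z$. Bi-Lipschitz maps have $\eta(t)=Ct$. Bonk and Kleiner~\cite{BK02} found
quasisymmetric parametrizations of Ahlfors $2$-regular, linearly locally connected spheres, and
Wildrick~\cite{Wi08} did so for planes. In these theorems $\eta$ is a power function whose
exponent depends on the space. The exponent can in fact be taken arbitrarily close to $1$.

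\begin{corollary}\label{planes}
Let $X$ be a complete, unbounded, Ahlfors $2$-regular and linearly locally connected metric
space homeomorphic to $\R^2$. For every $\eps\in(0,1)$ there is an $\eta$-quasisymmetric
homeomorphism $X\to\R^2$ with $\eta(t)=C\max\{t^{1-\eps},t^{1+\eps}\}$.
\end{corollary}

The proof of Theorem~\ref{char} has two parts. In sections~\ref{PA} and~\ref{finite} we realize
the weight over a range of scales of ratio $R$ by a diffeomorphism with distortion $R^{o(1)}$.
The principle that small losses are harmless when each step covers many scales is also behind
the H\"older extension theorem of Lytchak, Wenger and Young~\cite{LWY20}, where the maps need not
be injective. Composing our diffeomorphisms would multiply their dilatations. In
section~\ref{slow} we avoid this by deforming the conformal structure slowly back to the standard
one, on the sparse set where the weight needs further correction. Corollary~\ref{planes} is
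proved in section~\ref{last}.

\section{Piecewise affine homeomorphisms}\label{PA}

From now on we work in the plane, and $\abs{E}$ is the area of $E$. If $\Omega\ne\R^2$ is open,
we put $d(x)=\dist(x,\R^2\setminus\Omega)$. Triangulations of planar sets are locally finite and
have straight edges. A triangulation is \emph{fat} if its angles are bounded below by a positive
constant. Its vertices then have bounded degree, and triangles that meet have comparable
diameters. A convex polygon has \emph{bounded shape} if its sides are comparable and its angles
are bounded away from $0$ and $\pi$. In this section the constants $c$, $C$ and those implicit in
$\lesssim$ and $\approx$ depend only on such bounds and on the number $C_0$ below.

We use two criteria for injectivity. The first comes from degree theory: a piecewise affine map of
a triangulated disk that preserves orientation on every triangle, and maps the boundary
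homeomorphically onto a Jordan curve, is a homeomorphism onto the closed region bounded by that
curve. The second is Floater's form of a theorem of Tutte~\cite{Tu63}.

\begin{theorem}\label{tutte}\cite[Theorem~4.1]{Fl03}
Let $u$ be a map of a triangulated disk that is affine on triangles and takes the boundary
homeomorphically onto the boundary of a convex polygon $Z$. Suppose that the image of each
interior vertex is a convex combination, with positive coefficients, of the images of its
neighbors, and that no interior edge joining two boundary vertices is mapped into $\partial Z$.
Then $u$ is a homeomorphism onto $Z$.
\end{theorem}

The next lemma distributes area almost evenly among the triangles of an arbitrary disk. Drawing a
graph on the two sides of a Hamiltonian path is a standard device, see for
instance~\cite{KW02}.

\begin{lemma}\label{disk}
Let $\T$ be a fat triangulation of an open set, and let $D$ be a closed Jordan region formed by at
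most $n$ of its triangles, $n\ge2$. Let $Z$ be a convex polygon with
$B(0,1)\subset Z\subset B(0,C_0)$. Suppose that $b\colon\partial D\to\partial Z$ is a
sense-preserving homeomorphism that maps each edge affinely onto a segment of length at least
$1/n$. Then $b$ extends to a homeomorphism $D\to Z$ that maps each triangle of a fat triangulation
$\T'$ of $D$ affinely onto a triangle of area $\gtrsim1/(n\log n)$. Triangles of $\T$ and $\T'$ that
meet have comparable diameters, and $\T'$ divides each edge of $\partial D$ into a fixed number of
equal parts.
\end{lemma}

\begin{proof}
\emph{Step $1$. Cells.} Replace $\T$ by its barycentric subdivision. Move every boundary vertex of
$D$ inward along the bisector of the angle of $D$, by a small fixed multiple of the length of the
shortest edge at that vertex. This splits $D$ into a triangulated disk $D^-$ isomorphic to $D$ and a
ring of convex quadrilaterals, one for each boundary edge. Call the segments travelled by the
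vertices \emph{cross edges}. Dividing them into $N+3$ equal parts, where $N$ is a large constant
chosen in Step~3, we cut the ring into $N+3$ layers of quadrilaterals. These quadrilaterals and the
triangles of $D^-$ are the \emph{cells}. They have bounded shape.

We shall draw each cell as a polygon cut into boundedly many positively oriented triangles of area
$\gtrsim1/(n\log n)$. A side common to two cells will be drawn as the same broken line, and an edge
of $\partial D$ as its image under $b$, divided into $N$ equal parts. By the first criterion the
triangles then triangulate $Z$.

Such a drawing proves the lemma. Indeed, subdivide the triangulation of each polygon
barycentrically. Realize it in the corresponding cell by spacing the boundary vertices evenly along
each side and putting each interior vertex at the centroid of its neighbors. By
Theorem~\ref{tutte} this is a triangulation of the cell. It is fat, because only finitely many
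combinatorial types occur and the cells form a compact family up to similarity.

\emph{Step $2$. The disk $D^-$ and the innermost layer.} Join all boundary vertices of $D^-$ to a new
vertex $\infty$. Since we started with a barycentric subdivision, every cycle of length three in the
resulting triangulation of the sphere bounds a face. By Whitney's theorem~\cite{Wh31} such a
triangulation has a Hamiltonian cycle. Number the vertices of $D^-$ by $1,\dots,m$ along this cycle,
so that $m\lesssim n$, and place vertex $i$ at $(0,i)$. The cycle splits the faces into two sides. We
describe the side that the orientation puts on the right of the vertical axis; the other side is
drawn by the mirror construction. The edges $\{i,i+1\}$ belong to both sides.

Let $\Delta$ bound the degrees in $D^-$, and put $h=\log m$ and $\phi(t)=h+\log t$. Among the right
edges of $D^-$ going up from a vertex, assign to the $p$th longest the slope $p/(6\Delta h)$. Among
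those going down, assign to the $p$th longest the slope $-p/(6\Delta h)$. For an edge $e=\{i,j\}$,
$i<j$, let $e^-$ and $e^+$ be the points with abscissa $\phi(j-i)\in[h,2h]$ on the rays from $(0,i)$
and $(0,j)$ with the slopes assigned to $e$. Their heights differ from $i$ and $j$ by amounts between
$1/(6\Delta)$ and $1/3$. The \emph{arc} of $e$ is the broken line $(0,i),e^-,e^+,(0,j)$.

Consider a right face with vertices $i<k<j$ and edges $e=\{i,j\}$, $e_1=\{i,k\}$, $e_2=\{k,j\}$. Put
$t=j-i$, $t_1=k-i$, $t_2=j-k$. We draw the face as the region between the three arcs. It consists of
the triangles
\[
(0,i)\,e^-e_1^-,\qquad (0,k)\,e_1^+e_2^-,\qquad (0,j)\,e_2^+e^+
\]
and the hexagon $e_1^-e^-e^+e_2^+e_2^-e_1^+$. The three triangles are positively oriented and have
area $\gtrsim1$, by the choice of slopes. Cut the hexagon into six triangles with the common vertex
$(\zeta,k)$, where $2\zeta=\phi(t)+\phi(\max\{t_1,t_2\})$. Note that
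$\zeta-\phi(t_\nu)\ge\frac12\log(t/t_\nu)$ for $\nu=1,2$. Hence the signed areas are bounded below,
up to a constant factor, by
\[
\begin{aligned}
&t_1\log(t/t_1)&&\text{for the bases $e_1^+e_1^-$ and $e_1^-e^-$},\\
&t_2\log(t/t_2)&&\text{for the bases $e^+e_2^+$ and $e_2^+e_2^-$},\\
&t\log(t/\max\{t_1,t_2\})&&\text{for the base $e^-e^+$},\\
&\log(t/\min\{t_1,t_2\})&&\text{for the base $e_2^-e_1^+$}.
\end{aligned}
\]
Each of these numbers is at least $\log2$, because $t_1$ and $t_2$ are positive integers.

The remaining right faces have the form $\{i,j,\infty\}$, where $e=\{i,j\}$, $i<j$, is a boundary edge
of $D^-$. We draw the innermost quadrilateral adjacent to $e$ as the part of $[0,3h]\times[i,j]$
outside the arc of $e$. If $i=1$ we add to it the triangle $(0,0),(3h,1),(0,1)$, and if $j=m$ the
triangle $(0,m),(3h,m),(0,m+1)$. Thus the inner pieces of the cross edges are drawn horizontally,
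except for those at $1$ and $m$, which lie on the axis. The outer side of the quadrilateral consists
of at most three segments. Divide each of them into at least $\lfloor N/3\rfloor$ equal parts, with
$N$ parts in all. The polygon is made up of the triangles $(0,i),(3h,i),e^-$ and $(0,j),e^+,(3h,j)$, a
trapezoid of width at least $h$ with vertical sides, and the added triangles. So it can be cut into
boundedly many triangles of area $\gtrsim1$ using these division points.

Finally, the trapezoid between the axis and the arc of an edge $\{i,i+1\}$ is cut into two triangles
and added to the cell on that side of the edge. The drawing now fills the convex hexagon with vertices
$(0,0)$, $(\pm3h,1)$, $(\pm3h,m)$, $(0,m+1)$. Map it affinely onto a hexagon $Z_0$ with
$B(0,c)\subset Z_0\subset B(0,1/4)$. All areas become $\gtrsim1/(m\log m)$.

\emph{Step $3$. The other layers.} Let $\vartheta_p$ and $\vartheta_p'$ be the arguments of
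corresponding division points on $\partial Z_0$ and $\partial Z$, chosen increasing in $p$ and with
$\abs{\vartheta_p-\vartheta_p'}\le4\pi$. Consecutive arguments differ by at least $c/(Nn)$ and at most
$C/N$, where $c$ and $C$ do not depend on $N$. For $l=0,\dots,N$ let $z_{p,l}$ be the point with modulus
$(1+l/N)/3$ and argument $(1-l/N)\vartheta_p+(l/N)\vartheta_p'$. Join the division points on
$\partial Z_0$ radially to the points $z_{p,0}$, join $z_{p,l}$ to $z_{p,l+1}$ and $z_{p+1,l}$, and join
$z_{p,N}$ radially to $\partial Z$. Cut each resulting quadrilateral by a diagonal.

In the two radial layers the triangles have area $\gtrsim1/n$. In the other layers each triangle has a
chord of length $\gtrsim1/n$ of one circle as its base. Its apex lies on a neighboring circle, at
angular distance $O(1/N)$ from the base. Its signed height is therefore $1/(3N)-O(N^{-2})$, which is
positive for large $N$.
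\end{proof}

\begin{lemma}\label{redraw}
Let $\T$ be a fat triangulation of an open set $\Omega\ne\R^2$, and let $\Phi$ be a sense-preserving
homeomorphism of $\Omega$. Let $n\ge2$ and let $s>0$ be sufficiently small. Suppose that
$\diam\Phi(\tau)\le s\,d(\Phi(x))$ for $x\in\tau\in\T$, and that every disk $B(z,s\,d(z))$ meets at
most $n$ of the sets $\Phi(\tau)$. Then there is a sense-preserving homeomorphism $F$ of $\Omega$ such
that on each $\tau\in\T$
\[
\abs{F-\Phi}\lesssim s\,d(\Phi),\qquad
\norm{DF}\lesssim\frac{s\,d(\Phi)}{\diam\tau},\qquad
J_F\gtrsim\frac1{n\log n}\left(\frac{s\,d(\Phi)}{\diam\tau}\right)^2.
\]
It is affine on the triangles of a fat triangulation whose local size is comparable to that of $\T$.
\end{lemma}

\begin{proof}
Put $t=sd$, and let $C_1\ll C_2$ be large absolute constants. A Whitney decomposition yields a fat
triangulation of $\Omega$ by triangles of diameter $\approx C_2t$. On all edges at a vertex, mark the
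points whose distance from it is one third of the shortest of these edges, and join consecutive marks.
This tiles $\Omega$ by convex polygons of bounded shape, one for each vertex and one for each triangle.
Their sides form a graph $\Gamma$ in which every vertex has degree three.

We first copy $\Gamma$ into the curvilinear triangulation $\Phi(\T)$. For a vertex $v$ of $\Gamma$ let
$N_v$ be the union of the triangles $\Phi(\tau)$ that meet the closed disk of radius $C_1t(v)$ about
$v$. For an edge $e=[v,v']$, the edges of the triangles $\Phi(\tau)$ that meet $e$ form a connected
graph. Choose in it a simple path $P_e$ from $N_v$ to $N_{v'}$ that meets these sets only at its
endpoints. The sets $N_v$ are disjoint, the paths $P_e$ are disjoint, and $P_e$ misses $N_v$ unless
$v\in e$. In the edge graph of $N_v$ take a minimal tree containing the endpoints of the three paths
that arrive there. The trees and paths form the image of an embedding $\iota$ of $\Gamma$. The points
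$\iota(v)$ and the arcs $\iota(e)$ lie within $2C_1t$ of $v$ and $e$. The straight homotopy from
$\iota$ to the inclusion keeps each edge in its $2C_1t$-neighborhood.

For a tile $Z$ the Jordan curve $\iota(\partial Z)$ thus winds once about the center of $Z$. It bounds
a closed region $D_Z$ within $O(C_1t)$ of $Z$. Let $p\in\Omega\setminus\iota(\Gamma)$, and add the
winding numbers of $\iota(\partial Z)$ about $p$ over all tiles near $p$. Interior edges cancel, and the
homotopy shows that the sum is $1$. So $p$ lies in exactly one $D_Z$. Hence the regions $D_Z$ tile
$\Omega$ in the same pattern as the polygons $Z$.

Each $\Phi^{-1}(D_Z)$ consists of $\lesssim n$ triangles of $\T$. For every edge $e$ of $\Gamma$, map
the edges of the path $\Phi^{-1}(\iota(e))$ affinely onto equal parts of $e$. After rescaling,
Lemma~\ref{disk} extends these boundary values to homeomorphisms $\Phi^{-1}(D_Z)\to Z$, which together
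form $F$. The image of a triangle has diameter $\lesssim t$ and area $\gtrsim t^2/(n\log n)$, and the
estimates follow.
\end{proof}

We also need the classical smoothing of piecewise affine maps~\cite{Mu60}, with polynomial bounds.

\begin{lemma}\label{smooth}
Let $F$ be a sense-preserving homeomorphism of $\Omega$ that is affine on the triangles of a fat
triangulation. Let $a$ and $\ell$ be positive functions such that on each closed triangle $\tau$ the
values of $a$ are comparable and $\ell\approx\diam\tau$. Suppose that the singular values of $DF$ lie
between $a/L$ and $La$, where $L$ is large. Then there is a smooth map $g\colon\Omega\to\R^2$ with
$J_g>0$ and $\abs{g-F}\lesssim La\ell$, such that the singular values of $Dg$ lie between $L^{-C}a$ and
$L^Ca$, and $\norm{D^2g}\le L^Ca/\ell$. Here $C$ is absolute.
\end{lemma}

\begin{proof}
The construction is local, so we may assume that $a\approx\ell\approx1$. Near an edge
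$[0,1]\times\{0\}$ we have $F(x,y)=F_0(x,y)+y_+v$ with $F_0$ affine and $\abs v\lesssim L$. Fix a smooth
function $\chi$ with $0\le\chi'\le1$ and $\chi(y)=y_+$ for $\abs y\ge1$. Fix a smooth positive function
$\psi$ on $(0,1)$ equal to $x$ near $0$ and to $1-x$ near $1$. Replace $y_+$ by $t\chi(y/t)$, where
$t=L^{-5}\psi(x)$. Up to an error $O(L^{-4})$, the new derivative is a convex combination of the two
old ones. These differ by a matrix of rank at most one, so the Jacobian is still $\gtrsim L^{-2}$.
Different edges are treated in disjoint regions.

The new map is smooth off the vertices. In a disk of radius $r_0\approx1$ about a vertex it is, after
translations, homogeneous: $re^{i\vartheta}\mapsto r\rho(\vartheta)e^{i\Theta(\vartheta)}$, with
Jacobian $\rho^2\Theta'$. Here $\Theta$ has degree one and $\abs{\Theta(0)}\le\pi$. The functions
$\rho$, $1/\rho$, $\Theta'$, $1/\Theta'$, $\rho'$, $\rho''$, $\Theta''$ are bounded by $L^C$. Put
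$\rho_0=\min\rho$, and in this disk let
\[
g(re^{i\vartheta})=r\bigl((1-\alpha(r))\rho_0+\alpha(r)\rho(\vartheta)\bigr)
\exp\bigl(i(1-\beta(r))\vartheta+i\beta(r)\Theta(\vartheta)\bigr).
\]
The smooth functions $\beta$ and $\alpha$ increase from $0$ to $1$, the first on $[r_0/4,r_0/2]$ and
the second on $[r_0/2,r_0]$. At each point either $\abs g$ is independent of $\vartheta$ or $\arg g$ is
independent of $r$. Hence $J_g=r^{-1}\abs g\,\partial_r\abs g\,\partial_\vartheta\arg g\ge L^{-C}$. The
other bounds are immediate.
\end{proof}

\section{A finite range of scales}\label{finite}

In this section and the next, $w$ is an $A_\infty$ weight on $\R^2$ and $\delta=\delta_w$. Thus there
is $\beta\ge1$ such that for every disk or square $B$ and every measurable $E\subset B$
\begin{equation}\label{Ainf}
\left(\frac{\abs E}{\abs B}\right)^{\beta}\lesssim\frac{w(E)}{w(B)}\lesssim
\left(\frac{\abs E}{\abs B}\right)^{1/\beta}.
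\end{equation}
Unless stated otherwise, constants depend only on those in~\eqref{Ainf}. For a sense-preserving map $g$
we write $G_g=(Dg)^TDg/J_g$. This is a positive definite matrix of determinant $1$, and $\norm{G_g}$ is
the pointwise dilatation of $g$.

\begin{proposition}\label{core}
Suppose that $w$ satisfies condition~\eqref{c2} of Theorem~\ref{char}, and let $\gamma>0$. There are
arbitrarily large numbers $R$ for which the following holds with $K=R^\gamma$. Every open set
$\Omega\ne\R^2$ has a partition $\Q$ into dyadic squares and a sense-preserving diffeomorphism
$g\colon\Omega\to\Omega$ with these properties, where $\ell(x)$ is the side length of the square that
contains $x$.
\begin{enumerate}[(a)]
\item\label{pa} $\ell\le d/100$, $w(B(x,\ell(x)))\approx R^{-2}w(B(x,d(x)))$, and
$\ell(y)\approx\ell(x)$ whenever $\abs{x-y}\le10\ell(x)$.
\item\label{pb} $\abs{g(x)-x}\le d(x)/20$.
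\item\label{pc} The singular values of $Dg$ lie between $K^{-1}d/(R\ell)$ and $Kd/(R\ell)$.
\item\label{pd} $\norm{G_g}\le K$ and $\norm{DG_g}\le K/\ell$.
\end{enumerate}
\end{proposition}

\begin{proof}
We take $R=M^P$, where the integer $P\ge6$ is large in terms of $\gamma$, and $M$ is any number that is
large enough in terms of $P$ and $w$.

\emph{Step $1$. The induction.} Let $\Q_0$ consist of the maximal dyadic squares $W$ whose side is at
most $\dist(W,\R^2\setminus\Omega)/100$. Let $\Q_k$ consist of the maximal dyadic squares
$Q\subset W\in\Q_0$ with $w(Q)\le M^{-2k}w(W)$, and let $\ell_k$ be the corresponding side length
function. Then $w(Q)\approx M^{-2k}w(B(x,d(x)))$ for $x\in Q\in\Q_k$. By~\eqref{Ainf}, nearby squares of
comparable mass have comparable size. So~\eqref{pa} holds for $\ell_k$ with $M^k$ in place of $R$. Also,
each $Q\in\Q_k$ is a union of $\lesssim M^2$ squares of $\Q_{k+1}$, whose sides are at least $M^{-C}$
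times that of $Q$. Joining the center of each square of $\Q_k$ to all corners of squares of $\Q_k$ on its
boundary, we get a fat triangulation $\T_k$ of $\Omega$.

Put $a_k=d/(M^k\ell_k)$. For $0\le k\le P$ we construct sense-preserving, locally bi-Lipschitz
homeomorphisms $F_k$ of $\Omega$ such that
\begin{equation}\label{ind}
\norm{DF_k}\le M^{k/(2P)}a_k,\qquad J_{F_k}\ge M^{-3-k/P}a_k^2\qquad\text{a.e.},
\end{equation}
and $\abs{F_k(x)-x}\le(1/50+kM^{-1/3})d(x)\le d(x)/30$. The identity serves as $F_0$. Suppose that
$k<P$ and $F_k$ is given.

\emph{Step $2$. Making all triangles small.} We construct a homeomorphism $u$ of $\Omega$ that maps each
closed square $Q\in\Q_k$ onto itself and satisfies
\begin{equation}\label{small}
\diam u(\tau)\lesssim M^{1/(5P)-1}\diam Q\qquad\text{for }\tau\in\T_{k+1},\ \tau\subset Q.
\end{equation}
This is the only place where~\eqref{chain} is used.

Let $V$ be the set of vertices of $\T_{k+1}$ in $Q$. For $V'\subset V$ and $x,y\in V'$, let $D_{V'}(x,y)$
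be the minimum of $\sum\delta(x_{i-1},x_i)$ over the chains in $V'$ from $x$ to $y$. The points of $V$ are
$M^{-C}\diam Q$ apart. So~\eqref{chain} with a small $\eps$ shows that for large $M$ the metric $D_{V'}$
satisfies
\begin{equation}\label{theta}
\delta/\theta\le D_{V'}\le\delta,\qquad\text{where }\theta=M^{1/(10P)}.
\end{equation}

We first define $u$ on the boundaries of the squares. Let $[p,q]$ be a segment of $\partial Q$ between
consecutive corners of squares of $\Q_k$, and let $V'=V\cap[p,q]$. For $x\in V'$ put
\[
\varphi(x)=\max\{D_{V'}(p,y)\colon y\in V'\cap[p,x]\}.
\]
This function is nondecreasing, $\abs{\varphi(x)-\varphi(y)}\le\delta(x,y)$, and
$\varphi(q)\ge\delta(p,q)/\theta\gtrsim w(Q)^{1/2}/\theta$. Let $u(x)=p+(q-p)\varphi(x)/\varphi(q)$. Make
$u$ strictly monotone by taking a convex combination with the identity, with a very small coefficient on
the latter, and extend it affinely between the points of $V'$. The same definition is used for both
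squares adjacent to $[p,q]$. With $\lambda=w(Q)^{-1/2}\diam Q$ we have
\begin{equation}\label{bdry}
\abs{u(x)-u(y)}\lesssim\theta\lambda\,\delta(x,y)
\end{equation}
for $x,y\in V'$. For arbitrary $x,y\in V\cap\partial Q$, the shorter arc of $\partial Q$ between them has
length at most $2\abs{x-y}$ and meets boundedly many segments $[p,q]$. Since $w$ is doubling,
\eqref{bdry} holds for these points too.

By~\eqref{theta} and~\eqref{bdry}, the boundary values are $C\theta^2\lambda$-Lipschitz for $D_V$.
McShane's theorem, applied to each coordinate, gives a $C\theta^2\lambda$-Lipschitz extension to $V$.
Adjacent vertices have $\delta(x,y)\lesssim w(Q)^{1/2}/M$. So the extension maps them to points at
distance at most $t=C\theta^2M^{-1}\diam Q$.

To obtain an injective extension we use a discrete version of $p$-harmonic replacement
(compare~\cite{IKO11}). Among all extensions to $V$, let $u$ minimize
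\[
\sum_{[x,y]}\bigl(t^2+\abs{u(x)-u(y)}^2\bigr)^\nu,
\]
where the sum is over the edges of $\T_{k+1}$ in $Q$, and $2^\nu$ exceeds the number of these edges.
Comparison with the first extension gives $\abs{u(x)-u(y)}\le2t$ for every edge. The Euler--Lagrange
equations express the image of each interior vertex as a convex combination of the images of its
neighbors, with positive coefficients. The map $u$ preserves the sides and corners of $Q$, and no interior
edge has both ends on one side. By Theorem~\ref{tutte} the piecewise affine extension of $u$ is a
homeomorphism of $Q$. This proves~\eqref{small}.

\emph{Step $3$. A random displacement.} The map $u$ may crowd many triangles together. We spread them by
independent local translations, in the spirit of~\cite{GG12}. For $Q\in\Q_k$ let $\chi_Q$ be a cutoff
function equal to $1$ on $Q$ and to $0$ outside $2Q$, with $\abs{\nabla\chi_Q}\lesssim1/\diam Q$. Let
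$\xi_Q$ be independent random vectors, uniformly distributed in the closed disks of radius $c\diam Q$
about $0$. Put
\[
\Psi(x)=x+\sum_Q\chi_Q(x)\xi_Q,\qquad \Phi=F_k\circ\Psi\circ u.
\]
For small $c$ the sum is $\frac12$-Lipschitz on $\R^2$ and at most $\ell_k/2$ in size. So $\Psi$ is a
homeomorphism of $\Omega$ and $\Psi(Q)\subset2Q$. Set
\[
s=M^{(2k+1)/(4P)-k-1},\qquad n_0=s^2M^{2k+2}M^{3+k/P}.
\]
Then $M^{-P}\le s\le M^{-1/2}$ and $M^3\le n_0\le M^5$. By~\eqref{ind} and~\eqref{small}, for every
choice of the $\xi_Q$ we have $\diam\Phi(\tau)\le s\,d(\Phi(x))$ for $x\in\tau\in\T_{k+1}$.

Pick a point $y_\tau\in u(\tau)$ for each $\tau$. Choose a maximal set of points $z\in\Omega$ for which
the disks $B(z,s\,d(z)/4)$ are disjoint. For such a point let $U=F_k^{-1}(B(z,4s\,d(z)))$, and let $X_z$
be the number of triangles with $\Psi(y_\tau)\in U$. Write $X_z=\sum_QX_{z,Q}$, where $X_{z,Q}$ counts
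the triangles in $Q$. Then $0\le X_{z,Q}\lesssim M^2$. If $\tau\subset Q$, conditioning on all vectors
but $\xi_Q$ shows that $\Psi(y_\tau)\in U$ with probability $\lesssim\abs{U\cap2Q}/\abs Q$.
By~\eqref{ind},
\[
\mathbb{E}X_z\lesssim M^2\int_U\ell_k^{-2}
\lesssim\frac{M^{2k+2}M^{3+k/P}}{d(z)^2}\int_UJ_{F_k}\lesssim n_0.
\]
The variable $X_{z,Q}$ depends only on the $\xi_{Q'}$ with $2Q'\cap\overline Q\ne\varnothing$. So the
variables $X_{z,Q}$ split into boundedly many independent families. If independent variables take values
in $[0,b]$ and their sum has mean at most $\mu$, then the sum exceeds $3\mu$ with probability at most
$e^{-\mu/b}$. Hence for a suitable $n\approx n_0$
\[
\mathbb{P}(X_z>n)\lesssim\exp(-cn_0/M^2)\le e^{-cM}.
\]

The event $X_z>n$ is determined by the $\xi_Q$ with $Q\subset B(z,d(z)/4)$. It is therefore mutually
independent of all but $O(s^{-2})=O(M^{2P})$ of the other such events. The Lov\'asz local
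lemma~\cite[Chapter~5]{AS} states that finitely many events of probability at most $p$, each mutually
independent of all but $D$ others, can be avoided simultaneously if $ep(D+1)\le1$. It applies when $M$ is
large. The conditions $X_z\le n$ are closed in the product topology, so by compactness they can all be
satisfied at once. We fix such a choice of the $\xi_Q$. Every disk $B(z',s\,d(z'))$ then meets at most
$n$ of the sets $\Phi(\tau)$.

\emph{Step $4$. Redistribution of area.} Let $F_{k+1}$ be the map that Lemma~\ref{redraw} produces from
$\Phi$ and $\T_{k+1}$. Since $\diam\tau\approx\ell_{k+1}$ and $d(\Phi)\approx d$, we get
\[
\norm{DF_{k+1}}\lesssim M^{(2k+1)/(4P)}a_{k+1},\qquad
J_{F_{k+1}}\gtrsim\frac{M^{-3-k/P}}{\log M}\,a_{k+1}^2.
\]
For large $M$ this gives~\eqref{ind} for $k+1$. Moreover, $\abs{F_{k+1}-\Phi}\lesssim M^{-1/2}d$. The map
$\Psi\circ u$ moves points by at most $2\ell_k$. Hence $\abs{\Phi-F_k}$ is at most $d/50$ if $k=0$, and is
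$\lesssim M^{-1/2}d$ if $k\ge1$. The induction is complete.

\emph{Step $5$. Smoothing.} Take $\Q=\Q_P$, so that $a_P=d/(R\ell)$. The singular values of $DF_P$ lie
between $M^{-5}a_P$ and $M^5a_P$. Lemma~\ref{smooth} gives a smooth map $g$ that satisfies~\eqref{pc}
and~\eqref{pd} with $M^C$ in place of $K$, where $C$ is absolute. We choose $P\ge C/\gamma$. Since
$\abs{g-F_P}\lesssim M^5d/R$, property~\eqref{pb} holds. Extended by the identity outside $\Omega$, the map
$g$ is proper and has degree one, and $g^{-1}(\Omega)=\Omega$. As $J_g>0$ in $\Omega$, it is a
diffeomorphism of $\Omega$.
\end{proof}

\begin{remark}\label{extend}
By~\eqref{pa} and~\eqref{Ainf},
\begin{equation}\label{length}
R^{1/\beta}\lesssim d/\ell\lesssim R^\beta.
\end{equation}
In particular $Dg$ is bounded. The extension of $g$ by the identity is therefore a Lipschitz,
$K$-quasiconformal homeomorphism of $\R^2$. We denote it by $g$ as well.
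\end{remark}

\section{Slowly varying conformal structures}\label{slow}

This section contains the proof of Theorem~\ref{char}, and hence of Theorem~\ref{main}. For positive
definite matrices $G,G'$ of determinant $1$, let $\K(G,G')$ be the least number $k$ with $G\le kG'$. The
function $\log\K$ is a metric. If $G_f=G$ at a point, then $f\circ(G')^{-1/2}$ has dilatation $\K(G,G')$
at the corresponding point.

We need a distortion estimate whose constants do not depend on the maximal dilatation. It is a form of
the Teichm\"uller--Wittich--Belinski\u\i\ inequality.

\begin{lemma}\label{twb}
Let $f\colon\R^2\to\R^2$ be quasiconformal and $0<a\le r$. If
\[
\int_{B(0,2r)}(\norm{G_f}-1)\le a^2,
\]
then $\diam f(B(0,r'))\approx(r'/r)\diam f(B(0,r))$ for $a\le r'\le r$, with absolute constants.
\end{lemma}

\begin{proof}
The ring $\{r'<\abs z<2r\}$ has modulus $\lambda=\log(2r/r')\ge\log2$. Let $\lambda'$ be the modulus of its
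image. The integral of $(\norm{G_f}-1)/(2\pi\abs z^2)$ over the ring is at most $1$. Testing the connecting
and the separating curve families with multiples of $1/\abs z$ gives
\[
\lambda^2/(\lambda+1)\le\lambda'\le\lambda+1,
\]
see~\cite[Section~V.6]{LV73}. Thus $\abs{\lambda'-\lambda}\le1$ and $\lambda'\ge1/4$. Let $\rho$ be the
maximum of $\abs{f(z)-f(0)}$ on $\abs z=r'$, and let $\rho_*$ be its minimum on $\abs z=2r$. Monotonicity of
the modulus gives $\rho_*/\rho\le e^{\lambda'}$. Teichm\"uller's modulus theorem~\cite[Section~II.1]{LV73}
gives $\rho_*/\rho\gtrsim e^{\lambda'}$, because $\lambda'\ge1/4$. Hence
$\diam f(B(0,r'))\approx\rho\approx\rho_*r'/r$, and $\rho_*$ does not depend on $r'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{char}]
Assume~\eqref{c1}, and let $J_f$ be $\eps$-comparable to $w$. In this paragraph constants may depend on $f$.
Given a chain as in~\eqref{c2}, put $r=\abs{x_0-x_m}$, and let $k$ be the first index with
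$\abs{x_k-x_0}\ge r$. If $\abs{x_k-x_{k-1}}\ge r$, then $\delta(x_0,x_m)\lesssim\delta(x_{k-1},x_k)$ by
doubling. Otherwise the disks $B_{x_{i-1}x_i}$, $i\le k$, lie in $B=B(x_0,3r)$. By~\eqref{comp} and the
quasisymmetry of $f$,
\[
\sum_{i=1}^k\delta(x_{i-1},x_i)\gtrsim T^{-\eps/2}\frac{w(B)^{1/2}}{\abs{f(B)}^{1/2}}
\sum_{i=1}^k\abs{f(x_i)-f(x_{i-1})}\gtrsim T^{-\eps/2}w(B)^{1/2}.
\]
This proves~\eqref{c2}.

Now assume~\eqref{c2}. Fix a large number $A$ and put $\kappa=A^{-3}$. We shall obtain~\eqref{comp} with
$\eps\lesssim1/\log A$. The exponent $\gamma$ is chosen in Step~1 in terms of $A$. We then take $R$ from
Proposition~\ref{core}, so large that $K=R^\gamma$ dominates all constants depending on $A$ and $w$. Implicit
constants do not depend on $A$ or $R$ unless we say so.

\emph{Step $1$. Exceptional sets.} Let $\Omega\ne\R^2$ be open, take $\ell$ and $g$ from
Proposition~\ref{core}, and put
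\[
m=\lceil\kappa^{-1}\log K\rceil,\qquad G_i=G_g^{1-i/m}\quad(0\le i\le m).
\]
Thus $G_0=G_g$, $G_m=I$, and $\K(G_i,G_q)\le e^{\kappa\abs{i-q}}$. If $\abs{x-y}\le K^{-3}\ell(x)$, then
$\K(G_g(x),G_g(y))\le1+C/K$ by~\eqref{pd}. Powers with exponent in $[0,1]$ are operator monotone, so
\begin{equation}\label{cont}
\K(G_i(x),G_i(y))\le e^\kappa\qquad\text{if }\abs{x-y}\le K^{-3}\ell(x).
\end{equation}
Define the \emph{$i$-ellipses}
\[
\E_i(x,r)=\{y\colon\abs{G_i(x)^{1/2}(y-x)}<r\},\qquad x\in\Omega,\quad 0<r\le K^{-4}\ell(x).
\]
Such an ellipse has area $\pi r^2$ and lies between $B(x,K^{-1/2}r)$ and $B(x,K^{1/2}r)$. By~\eqref{cont}, two
$i$-ellipses that meet have almost the same shape. So for each $i$ the Vitali covering lemma holds for
$i$-ellipses with an absolute constant.

Let $H>0$. Let $E_m$ be the union of the disks $B(x,r)$, $x\in\Omega$, $r\le\ell(x)$, on which the mean of $w$
differs from its mean on $B(x,\ell(x))$ by a factor greater than $e^H$. For $i=m-1,\dots,1$ let $E_i$ be the
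union of the $i$-ellipses $\E$ with
\begin{equation}\label{defE}
\sum_{q>i}2^{q-i}\abs{E_q\cap\E}>\kappa\abs{\E},
\end{equation}
and put $E_0=\Omega$. These sets are open, and $E_0\supset E_1\supset\dots\supset E_m$. Nested sets of this kind
are a familiar way to build functions of small mean oscillation, as in~\cite{GJ78}. Here each set is adapted to
its own conformal structure.

Fix $x\in\Omega$, and let $B_i=B(x,(1+i/m)\ell(x))$ and $e_i=\abs{E_i\cap B_i}$. The disks in the definition of
$E_m$ that meet $B_m$ lie in $B^*=B(x,C\ell(x))$. The mean of $w$ on each of them is either at least $ce^H$ or at
most $Ce^{-H}$ times its mean on $B^*$. A disjoint family of the first kind has total area
$\lesssim e^{-H}\abs{B^*}$. A disjoint family of the second kind has total weight $\lesssim e^{-H}w(B^*)$, and so
total area $\lesssim e^{-H/\beta}\abs{B^*}$ by~\eqref{Ainf}. Hence $e_m\lesssim e^{-H/\beta}\ell(x)^2$.

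An $i$-ellipse that meets $B_i$ is contained in $B_{i+1}$. By~\eqref{defE} and the covering lemma,
\[
e_i\lesssim\kappa^{-1}\sum_{q>i}2^{q-i}e_q,\qquad 1\le i<m.
\]
Downward induction gives $e_1\le(C/\kappa)^me_m$. Since $m\le2\kappa^{-1}\log K$, there is $C_1\ge1$, depending
only on $A$ and the constants in~\eqref{Ainf}, such that the choice $H=C_1\log K$ yields
\begin{equation}\label{sparse}
\abs{E_1\cap B(x,\ell(x))}\le K^{-100}\ell(x)^2,\qquad x\in\Omega.
\end{equation}
We now fix $\gamma=1/(C_1\log A)$, so that
\begin{equation}\label{HR}
\log K\le H=\frac{\log R}{\log A}.
\end{equation}

The set $N=g(E_1)$ is sparse as well:
\begin{equation}\label{sparseN}
\abs{N\cap B(y,\rho)}\le K^{-70}\rho^2\qquad\text{if }y\in\R^2,\quad\rho\ge K^{-10}d(y)/R.
\end{equation}
Indeed, by~\eqref{pc} and~\eqref{sparse} we have $\abs{N\cap g(Q)}\lesssim K^{-96}\abs{g(Q)}$ for $Q\in\Q$. If
$g(Q)$ meets $B(y,\rho)$, its diameter is $\lesssim K(d(y)+\rho)/R$, so it lies in $B(y,K^{12}\rho)$. Summing
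over $Q$ gives~\eqref{sparseN}.

\emph{Step $2$. The mapping.} Let $\Omega_0$ be a disk. Given $\Omega_j$, apply Step~1 to it and let
$\Omega_{j+1}$ be the set $E_m$. From now on $d_j$, $\ell_j$, $g_j$, $N_j$ are the objects associated with
$\Omega_j$. If $\Omega_j$ is empty, then $g_j$ is the identity and $d_j=0$.

Define a conformal structure $G$ on $\R^2$ as follows. On $\Omega_j\setminus\Omega_{j+1}$ let
\[
G=G_i\quad\text{on }E_i\setminus E_{i+1},\qquad 0\le i<m,
\]
where $G_i$ and $E_i$ are those of $\Omega_j$. At all other points let $G=I$. Then $\norm G\le K$ everywhere,
however many generations there are. By the measurable Riemann mapping theorem there is a $K$-quasiconformal map
$f\colon\R^2\to\R^2$ with $G_f=G$ a.e.

The maps $f_j=f\circ g_j^{-1}$ are $K^2$-quasiconformal by Remark~\ref{extend}. Since $f_j=f$ outside
$\Omega_j$, and $G=G_{g_j}$ on $\Omega_j\setminus E_1$, we have almost everywhere
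\begin{equation}\label{fj}
G_{f_j}=G\ \text{ outside }\Omega_j,\qquad G_{f_j}=I\ \text{ on }\Omega_j\setminus N_j.
\end{equation}

Fix $x\in\Omega_0$, and abbreviate $d_j=d_j(x)$. For each $j$ with $x\in\Omega_j$ put
\[
\begin{gathered}
y_j=g_j(x),\qquad s_j=K^{-5}\ell_j(x),\\
A_j=\diam f_j(B(y_j,d_j/4)),\qquad D_{j+1}(r)=\diam f_{j+1}(B(x,r)).
\end{gathered}
\]
By~\eqref{sparse}, $d_{j+1}\le s_j$. From~\eqref{pb} we get
\begin{equation}\label{sand}
B(x,r/2)\subset g_{j+1}^{-1}(B(x,r))\subset B(x,2r)\qquad\text{for }r\ge d_{j+1}.
\end{equation}

\emph{Step $3$. The scales between $s_j$ and $d_j$.} Let $K^{-7}d_j/R\le r\le d_j/4$. Then
$B(y_j,2r)\subset\Omega_j$. By~\eqref{fj} and~\eqref{sparseN}, Lemma~\ref{twb} applies to $f_j$ in this disk with
$a=r/A$. Using it repeatedly, starting from $r=d_j/4$, we find that in the same range
\begin{equation}\label{block}
\Abs{\log\frac{A_j}{\diam f_j(B(y_j,r))}-\log\frac{d_j}{r}}\lesssim1+\frac{\log(d_j/r)}{\log A}.
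\end{equation}
Now $f_{j+1}=f_j\circ g_j\circ g_{j+1}^{-1}$. By~\eqref{sand} and~\eqref{pc}, the set
$g_j(g_{j+1}^{-1}(B(x,s_j)))$ lies between the disks about $y_j$ of radii $K^{-7}d_j/R$ and $K^{-3}d_j/R$.
Therefore~\eqref{block} and~\eqref{HR} give
\begin{equation}\label{first}
\Abs{\log\frac{A_j}{D_{j+1}(s_j)}-\log R}\lesssim\frac{\log R}{\log A}.
\end{equation}

\emph{Step $4$. The scales between $d_{j+1}$ and $s_j$.} In this step $E_i$, $G_i$ and $\E_i$ refer to
$\Omega_j$. For $p\ge1$ let $r_p=K^{-4}A^{-p}\ell_j(x)$, and let $i(p)$ be the largest $i$ with
$\E_i(x,2r_p)\subset E_i$. Then
\begin{equation}\label{level}
i(p)\le i(p+1)\le i(p)+1.
\end{equation}
The first inequality is clear. For the second, let $i=i(p+1)\ge2$. The ellipse $\E_{i-1}(x,2r_p)$ contains
$\E_i(x,2r_{p+1})$, so the density of $E_i$ in it is at least $A^{-2}>\kappa$. By~\eqref{defE} it lies in
$E_{i-1}$.

Suppose that $r_p\ge K^{-5}d_{j+1}$, and put $i=i(p)$ and $\E=\E_i(x,2r_p)$. We claim that
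\begin{equation}\label{mean}
\int_{\E}\bigl(\K(G_{f_{j+1}},G_i(x))-1\bigr)\lesssim\kappa r_p^2.
\end{equation}
On $N_{j+1}$ the integrand is at most $K^3$, and $\abs{N_{j+1}\cap\E}\lesssim K^{-69}r_p^2$
by~\eqref{sparseN}. So this part is negligible. Put $E_{m+1}=\varnothing$. Off $N_{j+1}$, \eqref{fj} gives
$G_{f_{j+1}}=G_q$ on $E_q\setminus E_{q+1}$ for all $q\le m$. Only indices $q\ge i$ occur in $\E$.
By~\eqref{cont} the integrand on $E_q\setminus E_{q+1}$ is at most $e^{\kappa(q-i+1)}-1$. This is
$\lesssim\kappa$ for $q\le i+1$, and $\lesssim2^{q-i-1}$ for larger $q$. If $i+2\le m$, the ellipse
$\E'=\E_{i+1}(x,4r_p)$ contains $\E$. By the maximality of $i$ it is not contained in $E_{i+1}$.
So~\eqref{defE} fails for $\E'$, that is,
\[
\sum_{q\ge i+2}2^{q-i-1}\abs{E_q\cap\E'}\le\kappa\abs{\E'}.
\]
This proves~\eqref{mean}.

Since $\kappa=A^{-3}$ and $A$ is large, we can apply Lemma~\ref{twb} to the map
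$z\mapsto f_{j+1}(x+G_i(x)^{-1/2}z)$ with $r=r_p$ and $a=r_p/(2A)$. By~\eqref{level}, the ellipse
$\E_{i(p+1)}(x,r_{p+1})$ lies between $\E_i(x,r_{p+1}/2)$ and $\E_i(x,2r_{p+1})$. Hence
\[
\diam f_{j+1}\bigl(\E_{i(p+1)}(x,r_{p+1})\bigr)\approx A^{-1}\diam f_{j+1}\bigl(\E_{i(p)}(x,r_p)\bigr),
\]
with absolute constants. A disk $B(x,r)$ with $d_{j+1}/K\le r\le s_j$ lies between two ellipses of this sequence
whose radii $r_p$ are within a factor $AK^{1/2}$ of $r$. It follows that
\begin{equation}\label{second}
\Abs{\log\frac{D_{j+1}(r')}{D_{j+1}(r)}-\log\frac{r'}r}\lesssim\frac{\log(r'/r)}{\log A}+\log K
\end{equation}
whenever $r>0$ and $d_{j+1}/K\le r\le r'\le s_j$.

If $x\in\Omega_{j+1}$, the disk $B(y_{j+1},d_{j+1}/4)$ lies between $B(x,d_{j+1}/5)$ and $B(x,d_{j+1})$.
So~\eqref{second} also gives
\begin{equation}\label{third}
\Abs{\log\frac{A_{j+1}}{D_{j+1}(d_{j+1})}}\lesssim\log K.
\end{equation}

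\emph{Step $5$. Summation over the generations.} Let $\omega(r)=w(B(x,r))^{1/2}$. By~\eqref{pa}
and~\eqref{Ainf},
\begin{equation}\label{mass1}
\Abs{\log\frac{\omega(d_j)}{\omega(s_j)}-\log R}\lesssim\log K.
\end{equation}
For $r>d_{j+1}$ the disk $B(x,r)$ is not contained in $\Omega_{j+1}$. By the definition of that set, and by
continuity at $r=d_{j+1}$,
\begin{equation}\label{mass2}
\Abs{\log\frac{\omega(r')}{\omega(r)}-\log\frac{r'}r}\le H\qquad
\text{for }r>0,\quad d_{j+1}\le r\le r'\le s_j.
\end{equation}
Put $b_j=\log(A_j/\omega(d_j))$. If $x\in\Omega_{j+1}$, we add~\eqref{first}, \eqref{second} and~\eqref{third},
compare with~\eqref{mass1} and~\eqref{mass2}, and use~\eqref{HR}. The result is
\begin{equation}\label{gen}
\abs{b_j-b_{j+1}}\lesssim\frac{\log R+\log(s_j/d_{j+1})}{\log A}\lesssim\frac{\log(d_j/d_{j+1})}{\log A}.
\end{equation}
The last inequality holds because $\log(d_j/s_j)\gtrsim\log R$, by~\eqref{length}.

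Let $b(r)=\log\bigl(\diam f(B(x,r))/\omega(r)\bigr)$, and write $O_R(1)$ for quantities bounded in terms of $A$,
$R$ and the constants in~\eqref{Ainf}. The map $f$ is quasisymmetric with constants depending on $K$.
By~\eqref{pb} and~\eqref{sand}, we thus have $b(d_j)=b_j+O_R(1)$, and
$b(r)=\log(D_{j+1}(r)/\omega(r))+O_R(1)$ for $r\ge d_{j+1}$. By~\eqref{length}, $b$ varies by $O_R(1)$ on
$[s_j,d_j]$. On $[d_{j+1},s_j]$ its variation is controlled by~\eqref{second} and~\eqref{mass2}.

The numbers $d_j$ either vanish eventually or decrease to $0$. Given $0<r\le r'\le d_0$, we sum~\eqref{gen} over
the intervals $[d_{j+1},d_j]$ contained in $[r,r']$, and use the preceding paragraph for the at most two
incomplete intervals. This yields
\begin{equation}\label{final}
\abs{b(r)-b(r')}\le\frac{C}{\log A}\log\frac{r'}r+O_R(1),
\end{equation}
where $C$ does not depend on $A$.

The estimate is uniform in $\Omega_0$ and $x$, and is unchanged if $f$ is followed by a similarity. Let $\Omega_0$
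run through the disks $B(0,n)$, and normalize the maps $f$ to fix two points. A subsequence converges locally
uniformly to a $K$-quasiconformal map that satisfies~\eqref{final} for all $x\in\R^2$ and all $0<r\le r'$. For this
map $J_f(B)=\abs{f(B)}$ is comparable to $(\diam f(B))^2$, with constants depending on $K$. So~\eqref{comp} holds
for concentric disks with $\eps=2C/\log A$. Since $J_f$ and $w$ are doubling, it holds for all nested disks.
\end{proof}

\section{Metric planes and higher dimensions}\label{last}

\begin{proof}[Proof of Corollary~\ref{planes}]
By Wildrick's theorem~\cite{Wi08} there is a quasisymmetric homeomorphism $\varphi\colon\R^2\to X$. Let $\mu$ be
the pullback of the two-dimensional Hausdorff measure of $X$. Quasisymmetry and Ahlfors regularity show that $\mu$
is doubling, and that $\mu(B_{xy})^{1/2}$ is comparable to the distance between $\varphi(x)$ and $\varphi(y)$.
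By~\cite{DS90}, such a measure is given by a strong $A_\infty$ weight $w$. Let $\beta$ be as in~\eqref{Ainf}, and
let $J_f$ be $(\eps/\beta)$-comparable to $w$. For distinct points $x,y,z$ we have
\[
\Abs{\log\frac{\abs{f(x)-f(y)}}{\abs{f(x)-f(z)}}-\log\frac{\delta_w(x,y)}{\delta_w(x,z)}}
\le\frac\eps\beta\Abs{\log\frac{\abs{x-y}}{\abs{x-z}}}+C
\le\eps\Abs{\log\frac{\delta_w(x,y)}{\delta_w(x,z)}}+C'.
\]
Hence $f\circ\varphi^{-1}$ is the required homeomorphism.
\end{proof}

\begin{remark}\label{space}
The argument of Semmes~\cite{Se96} shows that Theorem~\ref{main} fails in $\R^3$. For his Antoine's necklace $E$,
the function $w(x)=\dist(x,E)^9$ is a strong $A_\infty$ weight. Suppose that $w$ were $1$-comparable to the
Jacobian of a quasiconformal map $f$. Then $\abs{f(B(x,r))}\lesssim r^{11}$ for $x\in E$ and $r\le1$. So $f$ would
be H\"older continuous on $E$ with exponent $11/3$, and $f(E)$ would have Hausdorff dimension less than $1$. A
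compact subset of $\R^3$ of dimension less than $1$ has simply connected complement, whereas $E$ does not.
\end{remark}

Theorem~\ref{main} controls the means of $J_f/w$, in the sense of~\eqref{comp}, on all disks. It leaves open a
finer kind of approximation.

\begin{question}
Let $w$ be a strong $A_\infty$ weight on $\R^2$, and let $p<\infty$. Is there a quasiconformal mapping $f$ such that
$(J_f/w)^p$ is an $A_2$ weight?
\end{question}

\end{document}
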